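\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tn}[1]{\|#1\|_{\mathbb T}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[A criterion for positive Hausdorff dimension]{An arithmetic criterion for positive Hausdorff dimension of the critical almost Mathieu spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spectrum of the critical almost Mathieu operator has positive Hausdorff dimension if and only if the geometric means of the partial quotients of the irrational frequency are bounded.
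\end{abstract}

\maketitle

\section{Introduction}

\subsection{The context}
The critical almost Mathieu operator, or Harper's operator, acts on $\ell^2(\Z)$ by
\[
(H_{\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+2\cos(2\pi(n\alpha+\theta))\,u_n .
\]
It describes an electron on the square lattice with magnetic flux $2\pi\alpha$ per cell. We always take $\alpha=[a_1,a_2,\dots]\in(0,1)\setminus\Q$, with convergents $p_n/q_n$. The spectrum $\Sigma_\alpha\subset[-4,4]$ is then the same for all $\theta$. It has zero Lebesgue measure by the work of Last \cite{La} and Avila--Krikorian \cite{AK}, which raises the question of its fractal dimensions. Wilkinson--Austin \cite{WA} found numerically a box dimension close to $0.498$ at the golden mean, and they predicted the value $\log2/\log n$ for
\[
\alpha_n:=[n,n,n,\dots],\qquad n\text{ large}.
\]

Becker--Jitomirskaya--Krasovsky \cite{BJK} proved that $\dim_H\Sigma_\alpha\le1/2$ for every irrational $\alpha$. The dimension can vanish. Last--Shamis \cite{LS} showed this for a dense $G_\delta$ set of frequencies, and Avila--Last--Shamis--Zhou \cite{ALSZ} showed it whenever
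\[
\beta(\alpha):=\limsup_{n\to\infty}\frac{\log q_{n+1}}{q_n}>0 .
\]

To describe the known lower bounds, put
\[
A^*(\alpha):=\limsup_{n\to\infty}\frac{a_1+\dots+a_n}{n},\qquad
G^*(\alpha):=\limsup_{n\to\infty}(a_1\cdots a_n)^{1/n},
\]
and let $G_*(\alpha)$ be the lower limit of $(a_1\cdots a_n)^{1/n}$. Helffer--Liu--Qu--Zhou \cite{HLQZ} used the semiclassical analysis of Helffer--Sj\"ostrand \cite{HS1,HS2} to bound $\dim_H\Sigma_\alpha$ from below by a multiple of $\log G_*(\alpha)/A^*(\alpha)$, provided the $a_i$ are eventually very large. They deduced that
\[
\mathscr F:=\{\alpha\in(0,1)\setminus\Q:\ \dim_H\Sigma_\alpha>0\}
\]
is dense and of positive Hausdorff dimension. In \cite{HLQZ2} they showed that the dimension of the spectrum can be arbitrarily small for such frequencies. Recently Qu--Wang \cite{QW} proved that $\dim_H\Sigma_\alpha$ exceeds an absolute positive constant for almost every $\alpha$. Their argument needs the indices with $a_i\ge2048$ to have positive lower density. Neither method applies to the golden mean. In the other direction, the result of \cite{ALSZ} says nothing when $\beta(\alpha)=0$.

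\subsection{Main results}
We determine the set $\mathscr F$ exactly.

\begin{thm}\label{thm1}
For every $\alpha\in(0,1)\setminus\Q$,
\[
\dim_H\Sigma_\alpha>0\iff G^*(\alpha)<\infty\iff\sup_{n\ge1}\frac{\log q_n}{n}<\infty .
\]
\end{thm}

\begin{rem}
The dimension is therefore positive for every frequency of bounded type, including the golden mean. It is zero for every Liouville number. It is also zero for some Diophantine numbers, such as $[1,2,3,\dots]$ and $e-2=[1,2,1,1,4,1,1,6,\dots]$.

It was conjectured in \cite{HLQZ} that $A^*(\alpha)=\infty$ forces dimension zero. This fails by \cite{QW}, since $A^*(\alpha)=\infty$ almost everywhere. Theorem \ref{thm1} shows that the conjecture and its converse both hold once the arithmetic mean is replaced by the geometric mean.
\end{rem}

Theorem \ref{thm1} follows from two estimates which are uniform in the frequency.

\begin{thm}\label{thm2}
There is an absolute constant $c>0$ such that, for every irrational $\alpha$ and every open set $U$ meeting $\Sigma_\alpha$,
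\begin{equation}\label{lower}
\dim_H(\Sigma_\alpha\cap U)\ge c\,\liminf_{n\to\infty}\frac{\sum_{i=1}^n\log\log(a_i+2)}{\sum_{i=1}^n\log(a_i+1)}
\ge\frac{c\log\log3}{\log(2G^*(\alpha))}.
\end{equation}
Moreover, as $n\to\infty$,
\begin{equation}\label{lower-n}
\dim_H\Sigma_{\alpha_n}\ge(1-o(1))\frac{\log\log n}{\log n}.
\end{equation}
\end{thm}

\begin{thm}\label{thm3}
For every $d\in(0,1)$ there is $G_d<\infty$ such that $G^*(\alpha)>G_d$ implies $\dim_H\Sigma_\alpha\le d$.
\end{thm}

\begin{rem}
Up to the value of the constants, \eqref{lower} contains the bound of \cite{HLQZ}, because $G_*\le G^*\le A^*$. It also contains the bound of \cite{QW}, because $G^*$ equals Khinchin's constant almost everywhere. Estimate \eqref{lower-n} improves the order $\log n/n$ obtained in \cite{HLQZ}, and it shows that $\log 2/\log n$ is not the correct asymptotic value of the box dimension. We do not prove an upper bound of the same order as \eqref{lower}.
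\end{rem}

We use the chiral representation of \cite{BJK}, which turns $H_{\alpha,\theta}$ into a Jacobi matrix with arbitrarily small off-diagonal entries. For the lower bound we follow the plan of \cite{QW}: the spectral measure of the half-line matrix is H\"older continuous because its orthogonal polynomials grow, and they grow because two solutions span a large area near a small entry. The new ingredient is an exact partial fraction expansion, in the phase, of the fundamental solution (Lemma \ref{pf}). It gives an estimate which loses only an absolute constant at each scale $q_k$, whatever the partial quotients are (Proposition \ref{main}). This estimate is proved in Section \ref{s2}. We derive the lower bound from it in Section \ref{s3} and the upper bound in Section \ref{s4}.

\section{The Volterra kernel of the chiral model: main estimate}\label{s2}

The letters $c,C$ denote positive absolute constants which may change from line to line. We write $\N=\{0,1,\dots\}$ and $\tn{x}=\operatorname{dist}(x,\Z)$. An interval called $I$ is a finite interval of integers with $|I|$ sites, and $\|\cdot\|_I$ is the norm of $\ell^2(I)$. We use the standard facts $q_0=1$, $q_{k+2}\ge2q_k$, $a_k\le q_k/q_{k-1}\le a_k+1$, and
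\begin{equation}\label{cf}
\frac1{2q_{k+1}}<|q_k\alpha-p_k|<\frac1{q_{k+1}},\qquad
\tn{j\alpha}\ge\frac1{2q_k}\quad(0<|j|<q_k).
\end{equation}

\subsection{The chiral model}
Let $b(y)=2\sin\pi y$, so that $4\tn y\le|b(y)|\le2\pi\tn y$. For a phase $x\in\R$ put $b_j=b_j(x)=b(x+j\alpha)$ and
\[
(J_xu)_n=b_{n+1}u_{n+1}+b_nu_{n-1},\qquad n\in\Z .
\]
The spectrum of $J_x$ on $\ell^2(\Z)$ is $\Sigma_\alpha$ for every $x$ \cite[Section 3]{BJK}. One can also see this directly. We have $J_x=U_1+U_1^*+U_2+U_2^*$, where
\[
(U_1u)_n=-ie^{i\pi(x+n\alpha)}u_{n-1},\qquad (U_2u)_n=ie^{-i\pi(x+n\alpha)}u_{n-1}
\]
are unitaries with $U_1U_2=e^{2\pi i\alpha}U_2U_1$. The operator $H_{\alpha,\theta}$ has the same form, and the irrational rotation algebra is simple.

Since $b_0(0)=0$, the operator $J_0$ is the direct sum of its restriction $J$ to $\ell^2(\N)$ and of an operator unitarily equivalent to $J$. Let $\mu$ be the spectral measure of $J$ at the cyclic vector $\delta_0$. It is a probability measure with support $\Sigma_\alpha$. Its orthonormal polynomials are
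\begin{equation}\label{P}
P_n(E)=\frac{\det(E-J_0|_{[0,n)})}{b(\alpha)b(2\alpha)\cdots b(n\alpha)},\qquad P_0=1 .
\end{equation}
They satisfy $P_n(J)\delta_0=\delta_n$. The sequence $P(E)$, extended by zero to $n<0$, solves $J_0u=Eu$. For $L\ge1$, $I\subset\N$ and a Borel set $W\subset\R$, define
\[
S_L(E)=\sum_{n=0}^{L-1}P_n(E)^2,\qquad
\nu_I(W)=\sum_{n\in I}\int_WP_n^2\,d\mu=\|\chi_I1_W(J)\|_{\HS}^2 .
\]
Here $\chi_I$ is the projection onto $\ell^2(I)$ and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. Energies are always real, and we often omit $E$ from the notation.

\subsection{The Volterra kernel}
Set
\[
T_{n,m}(x)=\frac{\det(E-J_x|_{[m+1,n-1]})}{b_{m+1}\cdots b_n}\quad(n>m),\qquad T_{n,m}(x)=0\quad(n\le m),
\]
where the empty determinant is $1$. Clearly
\begin{equation}\label{cov}
T_{n+1,m+1}(x)=T_{n,m}(x+\alpha),\qquad T_{n,m}(x+1)=(-1)^{n-m}T_{n,m}(x).
\end{equation}
An interval $I=[n_-,n_+]$ is \emph{admissible} for $x$ if $b_j\ne0$ for $n_-<j\le n_+$. Every $I\subset\N$ is admissible for $x=0$. For admissible $I$ we put
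\[
T_I=(T_{n,m})_{n,m\in I},\qquad \Gamma_I=\Gamma_I(x,E)=\|T_I\|_{\HS}.
\]

Let $\mathscr S_I$ be the space of vectors in $\ell^2(I)$ which satisfy $J_xu=Eu$ at the sites $n_-<n<n_+$. It has dimension $2$ if $|I|\ge2$. For $n\ge m$, the sequence $n\mapsto T_{n,m}$ is the solution with values $0$ and $1/b_{m+1}$ at $m$ and $m+1$. Hence $(J_x-E)T_Ig=g$ at the interior sites of $I$, and for every sequence $\varphi$,
\begin{equation}\label{voc}
\chi_I\varphi-T_I\chi_I(J_x-E)\varphi\in\mathscr S_I .
\end{equation}
If $u,v\in\mathscr S_I$ are real with Wronskian $b_n(u_{n-1}v_n-u_nv_{n-1})=1$, then
\begin{equation}\label{gram}
T_{n,m}=u_mv_n-u_nv_m\quad(m\le n),\qquad
\Gamma_I^2=\|u\|_I^2\|v\|_I^2-\langle u,v\rangle^2 .
\end{equation}
This quantity is familiar from quantitative subordinacy theory \cite{JL,KKL}, and the next lemma consists of variants of standard arguments from that theory.

\begin{lem}\label{gen}
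Let $I=[n_-,n_+]$ be admissible for $x$.
\begin{itemize}
\item[(i)] If $I_1,\dots,I_s\subset I$ are disjoint intervals, then $\sum_l\Gamma_{I_l}\le\Gamma_I$.
\item[(ii)] Let $|I|\ge2$ and let $u:\Z\to\R$ solve $J_xu=Eu$. There is a real sequence $\tilde u$, equal to $u$ for $n\le n_-$ and to $0$ for $n\ge n_+$, such that
\[
\|\tilde u\|_I\le2\|u\|_I,\qquad\|(J_x-E)\tilde u\|\le\|u\|_I/\Gamma_I .
\]
\item[(iii)] Let $x=0$, $I\subset\N$ and $W\subset[E-r,E+r]$. Then $\nu_I(W)\le2+r^2\Gamma_I^2$.
\item[(iv)] For $x=0$ and $L\ge1$, we have $\mu([E-r,E+r])\le(1+r\Gamma_{[0,L)})^2/S_L(E)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By \eqref{gram}, $\Gamma_I$ is the square root of a Gram determinant. The function $\sqrt{\det}$ is superadditive on nonnegative $2\times2$ matrices, by Minkowski's inequality.

(ii) If $u$ vanishes on $I$, set $\tilde u_n=0$ for $n\ge n_-$. Otherwise take $v\in\mathscr S_I$ orthogonal to $\chi_Iu$ and with Wronskian $1$, and put $g=v/\|v\|_I^2$. Then $\|g\|=\|u\|_I/\Gamma_I$. Define $\tilde u$ to be $u$ on the left of $I$, $u+T_Ig$ on $I$, and $0$ on the right of $I$. Since $\langle u,g\rangle=0$ and $\langle v,g\rangle=1$, formula \eqref{gram} gives $\tilde u_{n_+}=0$ and $b_{n_+}\tilde u_{n_+-1}=g_{n_+}$. It follows that $(J_x-E)\tilde u=g$ on all of $\Z$, with $g$ extended by zero. Finally $\|T_Ig\|\le\Gamma_I\|g\|=\|u\|_I$.

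(iii) Let $\Pi$ be the orthogonal projection of $\ell^2(I)$ onto $\mathscr S_I$. Then $\|\Pi\chi_I1_W(J)\|_{\HS}^2\le2$. By \eqref{voc},
\[
(1-\Pi)\chi_I1_W(J)=(1-\Pi)T_I\chi_I(J-E)1_W(J),
\]
and this operator has Hilbert--Schmidt norm at most $r\Gamma_I$.

(iv) Let $I=[0,L)$, $W=[E-r,E+r]$ and $\varphi=1_W(J)\delta_0$, so that $\varphi_0=\|\varphi\|^2=\mu(W)$. As $b_0=0$, the vector in \eqref{voc} also satisfies the equation at the site $0$ (if $L\ge2$). It therefore equals $\varphi_0\chi_IP(E)$. Taking norms, we get $\mu(W)S_L^{1/2}\le(1+r\Gamma_I)\mu(W)^{1/2}$.
\end{proof}

\subsection{Expansion in the phase}
The half-line polynomials determine the kernel at every phase. Put $\omega_l(y)=1$ for odd $l$ and $\omega_l(y)=e^{i\pi y}$ for even $l$.

\begin{lem}\label{pf}
For $m<n$,
\[
T_{n,m}(x)=\sum_{j=m+1}^n(-1)^{j-1-m}P_{j-1-m}(E)P_{n-j}(E)\,\frac{\omega_{n-m}(x+j\alpha)}{b(x+j\alpha)} .
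\]
\end{lem}

\begin{proof}
Both sides are meromorphic in $x\in\mathbb C$, and both are multiplied by $(-1)^{n-m}$ under $x\mapsto x+1$. Since $\alpha$ is irrational, they have at most simple poles, located at $-j\alpha+\Z$ with $m<j\le n$.

At $x=-j\alpha$ we have $b_j=0$ and $b_{j\pm l}=\pm b(l\alpha)$. The determinant in $T_{n,m}$ then splits into two determinants, of sizes $j-1-m$ and $n-j$. They depend only on the squares of the off-diagonal entries, so by \eqref{P} their product is
\[
P_{j-1-m}P_{n-j}\prod_{l=1}^{j-1-m}b(l\alpha)\prod_{l=1}^{n-j}b(l\alpha)
=(-1)^{j-1-m}P_{j-1-m}P_{n-j}\prod_{m<l\le n,\ l\ne j}b_l .
\]
Hence the two sides have the same residues, and their difference is entire.

The determinant has degree at most $n-m-1$ in the $b_l$, so $T_{n,m}(x)\to0$ as $|\operatorname{Im}x|\to\infty$. The right side stays bounded as $\operatorname{Im}x\to-\infty$ and tends to $0$ as $\operatorname{Im}x\to+\infty$. By Liouville's theorem the difference vanishes.
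\end{proof}

For admissible $I=[n_-,n_+]$ we write this expansion as $T_I=\sum_{n_-<j\le n_+}R_j/b_j$, where
\begin{equation}\label{R}
(R_j)_{n,m}=(-1)^{j-1-m}P_{j-1-m}P_{n-j}\,\omega_{n-m}(x+j\alpha)\quad\text{if }m<j\le n,
\end{equation}
and the other entries are zero. Note that
\begin{equation}\label{Rnorm}
\|R_j\|_{\HS}^2=S_{j-n_-}\,S_{n_++1-j}.
\end{equation}
Given $x$ and $q=q_k$, we call $j\in\Z$ \emph{weak} if $\tn{x+j\alpha}<1/(4q)$. By \eqref{cf}, distinct weak indices differ by at least $q$.

\begin{prop}\label{main}
Let $q=q_k$, and let $I=[n_-,n_+]$ be admissible for $x$ with $|I|\le L$. For every $E\in\R$,
\[
\Big\|T_I-\sum_{n_-<j\le n_+,\ j\ \mathrm{weak}}\frac{R_j}{b_j}\Big\|_{\HS}\le C(L+q)S_L(E).
\]
\end{prop}

\begin{proof}
Put $\gamma_j=0$ if $j$ is weak and $\gamma_j=1/b_j$ otherwise. Consider the matrix $\mathcal C=(\gamma_{n-l})_{n\in I,\,0\le l<L}$. Cut each of its two index ranges into at most $\lceil L/q\rceil$ intervals of at most $q$ sites. In each block, the points $x+n\alpha$ are $1/(2q)$-separated modulo $1$, and so are the points $l\alpha$. By Lemma \ref{hilbert} in the appendix, each block has norm at most $Cq$. Hence $\|\mathcal C\|\le C(L+q)$.

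Let $g_l=(-1)^lP_l$ for $0\le l<L$ and $g_l=0$ otherwise. Put $\hat g(t)=\sum_lg_le^{ilt}$ and
\[
X_{n,m}=\sum_{0\le l<L}g_{n-1-m-l}\,P_l\,\gamma_{n-l},\qquad n\in I,\ m\in\Z .
\]
Then $\sum_mX_{n,m}e^{i(n-1-m)t}=\hat g(t)\sum_{0\le l<L}\gamma_{n-l}P_le^{ilt}$. By Parseval's identity,
\[
\sum_{n\in I}\sum_{m\in\Z}|X_{n,m}|^2\le\int_0^{2\pi}|\hat g(t)|^2\,\|\mathcal C\|^2S_L\,\frac{dt}{2\pi}=\|\mathcal C\|^2S_L^2 .
\]
The same bound holds for the array $X'$ built from $\gamma_j'=e^{i\pi(x+j\alpha)}\gamma_j$, because this only multiplies $\mathcal C$ by diagonal unitaries. By Lemma \ref{pf}, the matrix to be estimated has entries $X_{n,m}$ for odd $n-m$ and $X'_{n,m}$ for even $n-m$.
\end{proof}

We record two consequences, for $q=q_k$. If $|I|\le q$ and $(n_-,n_+]$ contains no weak index, then
\begin{equation}\label{up1}
\Gamma_I\le CqS_q .
\end{equation}
This applies to $I=[0,q)$ at $x=0$. Next, suppose $L\ge q$, $|I|\le L$ and $\tn{x+j\alpha}\ge\Delta>0$ for all $j\in I$. Then $I$ contains at most $2L/q$ weak indices, and \eqref{Rnorm} gives
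\begin{equation}\label{up2}
\Gamma_I\le CL\Big(1+\frac1{q\Delta}\Big)S_L .
\end{equation}

\section{The lower bound of the Hausdorff dimension}\label{s3}

Throughout this section the phase is $x=0$. We show that $S_{q_k}$ grows uniformly in the energy, and then convert this growth into a H\"older bound for $\mu$.

\subsection{Growth of the orthogonal polynomials}

\begin{prop}\label{growth}
There is an absolute constant $c_0>0$ such that, for all $0\le k<l$ and all $E\in\R$,
\[
S_{q_l}(E)\ge c_0\log(q_l/q_k)\,S_{q_k}(E).
\]
\end{prop}

\begin{proof}
Write $q=q_k$, $Q=q_l$ and $M=S_Q/S_q\ge1$. We may assume $Q\ge2q$. Let $\eta=1/(C_1Mq)$, where $C_1\ge4$ is a large absolute constant, and put
\[
\mathcal J=\{j\in[q,Q-q]:\ \tn{j\alpha}<\eta\},\qquad I_j=[j-q,j+q)\subset[0,Q).
\]
Each $j\in\mathcal J$ is weak at the scale $q$, and it is the only weak index in $(j-q,j+q)$. Proposition \ref{main} and \eqref{Rnorm} give
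\[
\Gamma_{I_j}\ge\frac{S_q}{2\pi\tn{j\alpha}}-CqS_{2q}\ge\frac{S_q}{4\pi\tn{j\alpha}},
\]
since $S_{2q}\le MS_q$ and $C_1$ is large. The elements of $\mathcal J$ are at least $q$ apart, so the $I_j$ split into two families of disjoint intervals. Lemma \ref{gen}(i), and \eqref{up1} at the scale $Q$, yield
\begin{equation}\label{sumup}
\sum_{j\in\mathcal J}\frac1{\tn{j\alpha}}\le\frac{8\pi\,\Gamma_{[0,Q)}}{S_q}\le CQM .
\end{equation}

For each integer $s$ with $1\le s\le\eta Q-1$, let $j_s\in[1,Q)$ satisfy $j_sp_l\equiv s \pmod Q$. Then $\tn{j_s\alpha}<(s+1)/Q\le\eta$. These indices are distinct and weak. None of them lies in $[1,q)$, and at most one lies in $(Q-q,Q)$. The left side of \eqref{sumup} is therefore at least
\[
Q\sum_{3\le s\le\eta Q}\frac1s\ge Q\log\frac{\eta Q}3 .
\]
We conclude that $\log(Q/q)\le CM+\log(3C_1M)\le CM$.
\end{proof}

\subsection{The measure of an interval}

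\begin{lem}\label{alt}
Let $q=q_k$ and let $W$ be a compact interval of positive length. Either $\mu(W)\le Cq|W|$, or there is $t\in W$ with $|W|\,qS_q(t)\le1$. In both cases
\begin{equation}\label{holder}
\mu(W)\le Cq|W|+\frac{C}{\inf_{\R}S_q}.
\end{equation}
\end{lem}

\begin{proof}
Put $r(t)=1/(qS_q(t))$. By Lemma \ref{gen}(iv) and \eqref{up1},
\[
\mu([t-r(t),t+r(t)])\le C/S_q(t)=Cq\,r(t).
\]
If $r(t)\ge|W|$ for some $t\in W$, we get the second alternative and \eqref{holder}. Otherwise take a minimal finite cover of $W$ by intervals $(t-r(t),t+r(t))$ with $t\in W$. No point belongs to three of them, and they all lie in an interval of length $3|W|$. Their total length is at most $6|W|$, which gives the first alternative.
\end{proof}

By Proposition \ref{growth} and \eqref{holder}, the measure $\mu$ has no atoms.

\subsection{Proof of Theorem \ref{thm2}}
Suppose that $\gamma>0$ satisfies
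\begin{equation}\label{gamma}
\inf_\R S_{q_k}\ge q_{k+1}^{\gamma}\qquad\text{for all large }k .
\end{equation}
For a short interval $W$, choose $k$ with $q_k^{1+\gamma}\le|W|^{-1}<q_{k+1}^{1+\gamma}$. Then \eqref{holder} gives $\mu(W)\le C|W|^{\gamma/(1+\gamma)}$. As $\mu(\Sigma_\alpha\cap U)>0$, the mass distribution principle \cite[Chapter 4]{Fal} shows that
\begin{equation}\label{dimgamma}
\dim_H(\Sigma_\alpha\cap U)\ge\frac{\gamma}{1+\gamma}.
\end{equation}

For $\alpha=\alpha_n$ we have $S_{q_k}\ge(c_0\log n)^k$ and $q_{k+1}\le(n+1)^{k+1}$. So \eqref{gamma} holds for all $\gamma<\log(c_0\log n)/\log(n+1)$, and \eqref{lower-n} follows.

For general $\alpha$, put
\[
\Lambda_n=\sum_{i\le n}\log\log(a_i+2),\qquad D_n=\sum_{i\le n}\log(a_i+1).
\]
Fix an absolute constant $t_*\ge2$ such that $c_0\log t\ge(\log(t+2))^{1/2}$ for $t\ge t_*$. Let $k_0=0$, and let $k_{s+1}$ be the least index with $t_s:=q_{k_{s+1}}/q_{k_s}\ge t_*$. Then $k_{s+1}-k_s\le C$, and $a_i\le t_s$ for $k_s<i\le k_{s+1}$. By Proposition \ref{growth},
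\[
\Lambda_{k_{s+1}}-\Lambda_{k_s}\le C\log\log(t_s+2)\le2C\log\big(S_{q_{k_{s+1}}}/S_{q_{k_s}}\big).
\]
If $k_s\le n<k_{s+1}$, then $a_i<t_*$ for $k_s<i\le n$, so that $\Lambda_n-\Lambda_{k_s}\le C$. Summing over $s$, we obtain an absolute constant $c_1\in(0,1)$ such that
\[
\log S_{q_n}(E)\ge c_1\Lambda_n-C\qquad\text{for all }n\text{ and }E .
\]
Now $\log q_{n+1}\le D_{n+1}$ and $\Lambda_{n+1}-\Lambda_n\le\log(D_{n+1}+1)=o(D_{n+1})$. Hence \eqref{gamma} holds for every positive $\gamma<c_1\liminf\Lambda_n/D_n$. Such a $\gamma$ is less than $1$, since $\Lambda_n\le D_n$. So \eqref{dimgamma} gives the first inequality of \eqref{lower} with $c=c_1/2$. The second follows from $\Lambda_n\ge n\log\log3$ and $D_n\le\sum_{i\le n}\log(2a_i)$. \qed

\section{The upper bound of the Hausdorff dimension}\label{s4}

For $K\ge1$ and $q_n\ge4$, put
\[
N=N_n=\lfloor q_n/4\rfloor,\qquad
\mathscr G_n(K)=\{E\in[-4,4]:\ S_N(E)\le q_n^K\}.
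\]
We cover $\mathscr G_n(K)$ by few intervals, and $\Sigma_\alpha\setminus\mathscr G_n(K)$ by very short ones. To count intervals at the scale $q_k$ we use the finite measures
\[
\lambda_k(W)=\sum_{j\ge0}\Big(1+\frac j{q_k}\Big)^{-2}\int_WP_j^2\,d\mu .
\]
They have no atoms, and $\lambda_0(\R)<2$. With $\tau_k=q_{k+1}/q_k$, the definition gives
\begin{equation}\label{lam}
\lambda_{k+1}\le\tau_k^2\lambda_k,\qquad
\nu_{[0,hq_k)}\le(1+h)^2\lambda_k,\qquad
\lambda_k(W)\le2\sup_{I\subset\N,\,|I|=q_k}\nu_I(W).
\end{equation}

\subsection{One large partial quotient}
In this subsection we fix $k$ and write
\[
q=q_k,\quad p=p_k,\quad Q=q_{k+1},\quad\tau=Q/q,\quad\sigma=q\alpha-p .
\]
Thus $Q<|\sigma|^{-1}<2Q$, and weak indices refer to the scale $q$. The phrase ``$\tau$ large'' refers to a threshold which depends only on the parameters $\varepsilon,\eta,K$ of the statement, and not on $\alpha$, $k$ or the energy.

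The first lemma says that an interval on which $\mu$ has average density close to $Q$ carries little $\lambda_{k+1}$-mass.

\begin{lem}\label{boot}
For every $\varepsilon\in(0,1)$ there is $\eta\in(0,\varepsilon)$ such that, for $\tau$ large, every compact interval $W$ with $\mu(W)\ge\tau^{-\eta}Q|W|>0$ satisfies $\lambda_{k+1}(W)\le\tau^{\varepsilon}$.
\end{lem}

\begin{proof}
Let $m=\lceil2/\varepsilon\rceil$, $\eta=\varepsilon/(8m+8)$ and $r=|W|$. The phase is $x=0$. Since $\mu(W)\ge\tau^{1-\eta}qr$ and $\tau$ is large, Lemma \ref{alt} gives $t\in W$ with $rqS_q(t)\le1$. An interval of at most $q$ sites contains at most one weak index, so it splits into at most two intervals to which \eqref{up1} applies. Lemma \ref{gen}(iii), at the energy $t$, therefore gives
\begin{equation}\label{crude}
\nu_I(W)\le C(1+|I|/q)\qquad\text{for all }I\subset\N .
\end{equation}

\smallskip
\noindent{\bf Claim.} {\it Let $L\ge q$ be an integer, let $X\ge1$, and suppose that $\nu_{[0,L)}(W)\le\tau^{-\eta}X$. Then $\nu_{I'}(W)\le CX\log\tau$ for every interval $I'\subset\N$ with $|I'|\le\min(XL,Q)$.}
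\smallskip

\noindent$\lhd$ Since $\nu_{[0,L)}(W)=\int_WS_L\,d\mu$, there is $E\in W$ with
\[
S_L(E)\le\frac{\tau^{-\eta}X}{\mu(W)}\le\frac X{Qr}.
\]
Let $\varrho(j)=\operatorname{dist}(j,\sigma^{-1}\Z)$. Then $\varrho(j)<Q$, and
\[
\tn{j\alpha}\ge\frac{\tn{jq\alpha}}q=\frac{|\sigma|\varrho(j)}q\ge\frac{\varrho(j)}{2qQ}.
\]
Suppose that $q\le\ell\le L$, $|I|\le\ell$ and $\varrho\ge X\ell$ on $I$. Then $X\ell<Q$, and \eqref{up2} gives
\[
\Gamma_I(0,E)\le C\ell\Big(1+\frac{2Q}{X\ell}\Big)S_L(E)\le\frac Cr .
\]
By Lemma \ref{gen}(iii), $\nu_I(W)\le C$ for every such $I\subset\N$.

As $|I'|<|\sigma|^{-1}$, we can cut $I'$ into at most three intervals on each of which $\varrho$ is affine with slope $\pm1$. Consider one of them. Its part where $\varrho<Xq$ has at most $Xq+1$ sites, and contributes at most $CX$ by \eqref{crude}. For $s\ge0$, its part where $2^sXq\le\varrho<2^{s+1}Xq$ is empty unless $2^s<\tau$. With $\ell=\min(2^sq,L)$, this part has at most $X\ell+1$ sites, and $\varrho\ge X\ell$ on it. It is thus a union of at most $X+2$ intervals $I$ as above, and contributes at most $CX$. Summing over $s$ proves the claim. \hfill$\rhd$
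\smallskip

For $0\le s\le m$ put
\[
L_s=\min\big(Q,\ q\lceil\tau^{1/m}\rceil^s\big),\qquad X_s=\tau^{1/m+2(s+1)\eta}.
\]
We show by induction that $\nu_I(W)\le\tau^{-\eta}X_s$ whenever $I\subset\N$ and $|I|\le L_s$. For $s=0$ this follows from \eqref{crude}. For $\tau$ large we have $L_{s+1}\le\min(X_sL_s,Q)$ and $CX_s\log\tau\le\tau^{-\eta}X_{s+1}$, so the claim gives the inductive step. Finally $L_m=Q$ and $X_m\le\tau^{3\varepsilon/4}$. By \eqref{lam}, $\lambda_{k+1}(W)\le2\tau^{3\varepsilon/4}\le\tau^\varepsilon$.
\end{proof}

The second lemma produces such an interval around every energy at which $S_L$ does not grow too fast just beyond $L=q$.

\begin{lem}\label{dense}
For all $\eta\in(0,1)$ and $K\ge1$ there is a positive integer $B$ with the following property. If $\tau$ is large and $S_{Bq}(E)\le\tau^KS_q(E)$, then $E$ is the center of a compact interval $W$ such that
\[
\mu(W)\ge\tau^{-\eta}Q|W|>0,\qquad\lambda_k(W)\ge\tau^{-\eta}.
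\]
\end{lem}

\begin{proof}
Take $B=5^{\lceil2K/\eta\rceil}$ and $M=\tau^{\eta/2}$. By the pigeonhole principle there is a power $h$ of $5$, with $1\le h\le B/5$, such that $\ell=hq$ satisfies
\begin{equation}\label{doubling}
S_{5\ell}\le MS_\ell .
\end{equation}
Below, $c_B$ and $C_B$ denote positive constants depending only on $B$.

\smallskip
\noindent{\bf Claim.} {\it There is an interval $I\subset[\ell,5\ell)$ with $\Gamma_I(0,E)\ge c_BQS_\ell$.}
\smallskip

\noindent$\lhd$ For $h\le s\le3h-2$ let $I_s=[sq,sq+2\ell)\subset[\ell,5\ell)$. By \eqref{cov}, $\Gamma_{I_s}(0,E)$ is the Hilbert--Schmidt norm of $T^{(s)}:=T_{[0,2\ell)}(s\sigma)$. At the phase $x=s\sigma$, the index $j=s'q$ with $1\le s'\le2h-1$ satisfies
\[
x+j\alpha=s'p+(s+s')\sigma,\qquad |(s+s')\sigma|\le B/Q<1/(4q).
\]
These indices are therefore weak. No other index in $(0,2\ell)$ is weak, because weak indices are at least $q$ apart. For $0<|y|\le1/4$ we have
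\[
\frac{\omega_l(s'p+y)}{b(s'p+y)}=(-1)^{ls'p}\Big(\frac1{2\pi y}+O(1)\Big).
\]
Let $Y_{s'}$ be the matrix \eqref{R} for $j=s'q$ on $[0,2\ell)$, with the factor $\omega_{n-m}(x+j\alpha)$ replaced by $(-1)^{(n-m)s'p}$. It does not depend on $s$. Proposition \ref{main} gives
\[
\Big\|T^{(s)}-\frac1{2\pi\sigma}\sum_{s'=1}^{2h-1}\frac{Y_{s'}}{s+s'}\Big\|_{\HS}\le C_B\,qS_{2\ell},\qquad h\le s\le3h-2 .
\]
The square Cauchy matrix $(1/(s+s'))$ is invertible and depends only on $h\le B$. Also $\|Y_h\|_{\HS}=S_\ell$ by \eqref{Rnorm}. Solving for $Y_h$ and using \eqref{doubling}, we get
\[
QS_\ell\le C_B\big(\max_s\Gamma_{I_s}(0,E)+qMS_\ell\big).
\]
Since $qM=\tau^{\eta/2-1}Q$, the claim follows for $\tau$ large. \hfill$\rhd$
\smallskip

Apply Lemma \ref{gen}(ii) to $u=P(E)$ and this interval. We obtain a vector $\varphi$ supported in $[0,5\ell)$ such that
\[
\varphi_0=1,\quad S_\ell\le\|\varphi\|^2\le4MS_\ell,\quad
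\|(J-E)\varphi\|\le\frac r2\|\varphi\|,\quad\text{where } r=\frac{2\sqrt M}{c_BQS_\ell}.
\]
With $W_0=[E-r,E+r]$, it follows that
\[
\nu_{[0,5\ell)}(W_0)\ge\frac{\|1_{W_0}(J)\varphi\|^2}{\|\varphi\|^2}\ge\frac34 .
\]
By \eqref{lam}, $\lambda_k(W_0)\ge\frac34(1+B)^{-2}\ge\tau^{-\eta}$.

It remains to find $r'\ge r$ such that $W=[E-r',E+r']$ satisfies $\mu(W)\ge2r'\tau^{-\eta}Q$. If there were no such $r'$, a dyadic decomposition would give
\[
\int\frac{d\mu(t)}{(t-E)^2+r^2}\le\frac{10\tau^{-\eta}Q}{r}.
\]
We would then have
\[
1=|\langle\delta_0,\varphi\rangle|^2\le\|(J-E-ir)^{-1}\delta_0\|^2\,\|(J-E+ir)\varphi\|^2
\le\frac{10\tau^{-\eta}Q}r\cdot5r^2MS_\ell .
\]
The right side equals $100c_B^{-1}\tau^{-\eta/4}$, which is less than $1$ for $\tau$ large.
\end{proof}

\subsection{A cover of $\mathscr G_n(K)$}

\begin{prop}\label{tree}
For all $\varepsilon\in(0,1)$ and $K\ge1$ there is $C_2=C_2(\varepsilon,K)$, independent of $\alpha$, such that $\lambda_n(\mathscr G_n(K))\le C_2^{\,n}q_n^{4\varepsilon}$ whenever $q_n\ge4$.
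\end{prop}

\begin{proof}
Take $\eta$ from Lemma \ref{boot}, and take $B$ from Lemma \ref{dense} applied with $\eta$ and $K/\varepsilon$. Choose $\tau_*\ge4B$ above the thresholds of both lemmas. Call an index $k\in[0,n)$ \emph{large} if $\tau_k\ge\tau_*$. For a large index $k$, say that $E$ is \emph{tame at $k$} if
\[
S_{Bq_k}(E)\le\tau_k^{K/\varepsilon}S_{q_k}(E).
\]

For large $k$ we have $Bq_k\le\min(q_{k+1},N)$. Since $S_L$ is nondecreasing in $L$ and $S_1=1$, the product of the ratios $S_{Bq_k}/S_{q_k}$ over any set of large indices is at most $S_N$. Thus, if $E\in\mathscr G_n(K)$, the set $\mathcal B$ of large indices at which $E$ is not tame satisfies
\begin{equation}\label{bad}
\prod_{k\in\mathcal B}\tau_k\le q_n^\varepsilon .
\end{equation}

Fix a set $\mathcal B$ of large indices satisfying \eqref{bad}. Let $\mathscr E$ be the set of $E\in[-4,4]$ which are tame at every large $k\notin\mathcal B$. Let $Z_k$ be the least number of compact intervals of $\lambda_k$-mass at most $1$ needed to cover $\mathscr E$. As the measures have no atoms, an interval of mass at most $X$ can be cut into $\lceil X\rceil$ intervals of mass at most $1$. Hence $Z_0\le2$ and, by \eqref{lam},
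\begin{equation}\label{step1}
Z_{k+1}\le2\tau_k^2Z_k\qquad\text{for all }k .
\end{equation}

Now let $k\notin\mathcal B$ be large, and let $V$ be a compact interval with $\lambda_k(V)\le1$. The points of $V$ which are tame at $k$ form a compact set. Cover it by the interiors of the intervals $W$ from Lemma \ref{dense}, and pass to a minimal finite subcover. No point belongs to three of these open intervals. At most four of them contain an endpoint of $V$. The others lie in $V$ and have $\lambda_k$-mass at least $\tau_k^{-\eta}$, so there are at most $2\tau_k^\eta$ of them. By Lemma \ref{boot}, each $W$ has $\lambda_{k+1}$-mass at most $\tau_k^\varepsilon$. Therefore
\begin{equation}\label{step2}
Z_{k+1}\le(4+2\tau_k^\eta)\lceil\tau_k^\varepsilon\rceil Z_k\le12\tau_k^{2\varepsilon}Z_k .
\end{equation}

We use \eqref{step2} for large $k\notin\mathcal B$ and \eqref{step1} for the other indices. With \eqref{bad} and $\prod_{k<n}\tau_k=q_n$, this gives
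\[
\lambda_n(\mathscr E)\le Z_n\le2(12\tau_*^2)^nq_n^{4\varepsilon}.
\]
There are at most $2^n$ choices of $\mathcal B$, and the corresponding sets $\mathscr E$ cover $\mathscr G_n(K)$.
\end{proof}

\begin{cor}\label{cover1}
For all $\varepsilon\in(0,1)$ and $K\ge1$ there is $C_3=C_3(\varepsilon,K)$, independent of $\alpha$, such that for large $n$ the set $\mathscr G_n(K)$ is covered by at most $C_3^{\,n}q_n^{4\varepsilon}$ intervals of length $4q_n^{-1/3}$.
\end{cor}

\begin{proof}
Write $q=q_n$ and $r=q^{-1/3}$. For $E\in\mathscr G_n(K)$ put
\[
\psi(t)=\Big(1-\frac{(t-E)^2}{64}\Big)^{\lfloor(N-1)/2\rfloor},\qquad
W_E=[E-r,E+r]\cap\mathscr G_n(K+2).
\]
The polynomial $\psi$ has degree less than $N$. Expanding it in the $P_j$ gives $\psi(t)^2\le S_N(t)\int\psi^2d\mu$ for all real $t$. At $t=E$ this shows that $\int\psi^2d\mu\ge q^{-K}$.

On $[-4,4]$ we have $0\le\psi\le1$, and $\psi^2\le\exp(-cq^{1/3})$ where $|t-E|>r$. Also $\mu\{S_N>q^{K+2}\}\le q^{-K-1}$, because $\int S_N\,d\mu=N$. For large $n$, the set $W_E$ thus carries at least half of $\int\psi^2d\mu$. By \eqref{lam},
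\[
4\lambda_n(W_E)\ge\int_{W_E}S_N\,d\mu\ge\frac{\int_{W_E}\psi^2d\mu}{\int\psi^2d\mu}\ge\frac12 .
\]
So a subset of $\mathscr G_n(K)$ whose points are more than $2r$ apart has at most $8\lambda_n(\mathscr G_n(K+2))$ elements. We take a maximal such subset and apply Proposition \ref{tree}.
\end{proof}

\subsection{A cover of the rest of the spectrum}

\begin{prop}\label{cover2}
There is an absolute constant $C_4$ such that, for $K\ge1$ and $q=q_n$ large, the set $\Sigma_\alpha\setminus\mathscr G_n(K)$ is covered by $2q^5$ intervals of length $q^{C_4-K/2}$.
\end{prop}

We show that these energies have very accurate quasimodes supported on fewer than $2q$ sites, and we then count such quasimodes. The idea of cutting at the small off-diagonal entries comes from \cite{BJK}. The intertwining relation in Step 3 is an analogue, for two distinct phases, of the commutator identity used there to control the dependence on the phase.

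\begin{proof}
{\it Step 1. If $|y|\le2/q$ and $y\notin\Z+\alpha\Z$, then}
\begin{equation}\label{barrier}
S_N(E)^{1/2}\le q^C\,\Gamma_{[-N,N]}(y,E).
\end{equation}
Let $1\le\ell\le N$ and $D(x)=\det(E-J_x|_{[1,\ell-1]})$. This is a $1$-periodic trigonometric polynomial of degree at most $(\ell-1)/2$. After multiplication by a power of $z=e^{2\pi ix}$, it becomes a polynomial in $z$ of degree less than $\ell$. We have
\[
D(-\alpha)=P_{\ell-1}\prod_{j=1}^{\ell-1}b(j\alpha),\qquad
D(y+m\alpha)=T_{m+\ell,m}(y)\prod_{j=m+1}^{m+\ell}b(y+j\alpha).
\]
We apply Lagrange interpolation with the $\ell$ nodes $y+m\alpha$, $-\ell\le m\le-1$. Since $|e^{2\pi ix}-e^{2\pi ix'}|=|b(x-x')|$, we get
\[
|P_{\ell-1}|\le\sum_{m=-\ell}^{-1}|T_{m+\ell,m}(y)|\;
\frac{\prod\limits_{m<j\le m+\ell}|b(y+j\alpha)|}{\prod\limits_{m<j\le m+\ell,\ j\ne0}|b(j\alpha)|}\cdot
\frac{\prod\limits_{-\ell<j\le0,\ j\ne m+1}|b(y+j\alpha)|}{\prod\limits_{-\ell<j<0}|b(j\alpha)|}.
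\]
For $0<|j|<q$, both $|b(y+j\alpha)|$ and $|b(y)|$ are at most $\big(1+\pi/(q\tn{j\alpha})\big)|b(j\alpha)|$. Hence each of the two fractions is at most
\[
2\exp\Big(\frac\pi q\sum_{0<|j|<q}\frac1{\tn{j\alpha}}\Big)\le q^C .
\]
The last inequality holds because the points $j\alpha$, $0\le j<q$, are $1/(2q)$-separated modulo $1$. Summing over $\ell$ gives \eqref{barrier}.

\smallskip
{\it Step 2. Quasimodes.} Fix $x\notin\Z+\alpha\Z$, so that every interval is admissible. By the generalized eigenfunction expansion \cite{Be}, the energies in $\Sigma_\alpha$ for which $J_xu=Eu$ has a nonzero, real, polynomially bounded solution are dense in $\Sigma_\alpha$. Let $\mathscr D$ be the set of those which also satisfy $S_N(E)>q^K$. This condition is open, so it suffices to cover $\mathscr D$ by closed intervals of the stated number and length.

Let $E\in\mathscr D$ and let $u$ be such a solution. Choose $m_0$ maximizing $|u_m|e^{-|m|/q}$, and normalize $u_{m_0}=1$. Then $|u_m|\le e^{|m-m_0|/q}$ for all $m$. Let $(j_s)_{s\in\Z}$ be the increasing enumeration of the integers $j$ with $\tn{x+j\alpha}\le2/q$. Since $|\alpha-p_n/q|<q^{-2}$, any $q$ consecutive integers contain one of them, and so $j_{s+1}-j_s\le q$. For $I_s=[j_s-N,j_s+N]$, formulas \eqref{cov} and \eqref{barrier} give $\Gamma_{I_s}(x,E)\ge q^{K/2-C}$.

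Let $u^{(s)}$ be the sequence obtained from $u$ and $I_s$ by Lemma \ref{gen}(ii). The difference $\varphi^{(s)}=u^{(s+1)}-u^{(s)}$ is supported in $[j_s-N,j_{s+1}+N]$. The telescoping sum $\sum_s\varphi^{(s)}_{m_0}$ equals $1$ and has at most $2q$ nonzero terms. So $|\varphi^{(s)}_{m_0}|\ge1/(2q)$ for some $s$. For this $s$ we have $|u|\le e^2$ on $I_s\cup I_{s+1}$, and hence $\|(J_x-E)\varphi^{(s)}\|\le q^{C-K/2}$. We now normalize and translate this vector, and use $J_{x+2}=J_x$. We obtain a phase $x_E\in[0,2)$ and a real unit vector $\varphi_E$, supported in $[0,q+2N]$, such that
\[
\|(J_{x_E}-E)\varphi_E\|\le\kappa:=q^{C_5-K/2},
\]
where $C_5$ is an absolute constant.

\smallskip
{\it Step 3. Counting.} Cut $[0,2)$ into $q^4$ intervals of length $2q^{-4}$, and sort the energies $E\in\mathscr D$ into classes according to the interval containing $x_E$. Let $E,E'$ belong to the same class. Write $x=x_E$, $x'=x_{E'}$ and $y=(x-x')/2$, so that $|y|\le q^{-4}$. Define a matrix $F$ on $\ell^2([-1,q+2N+1])$ by
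\[
F_{l,m}=(-1)^s\frac{b(y)}{b(y+s\alpha)}\ \text{ if }l-m=2s,\qquad F_{l,m}=0\ \text{ if }l-m\text{ is odd},
\]
with $F=1$ when $y=0$. Only values $|s|<q$ occur. By \eqref{cf}, the off-diagonal entries are at most $2\pi q^{-3}$ in modulus, so $\|F-1\|\le4\pi q^{-2}$.

We check that $(J_xF-FJ_{x'})_{l,m}=0$ for $l,m\in[0,q+2N]$. This is clear if $y=0$ or if $l-m$ is even. If $l-m=2s+1$, the entry equals
\[
F_{l+1,m}\big(b(x+(l+1)\alpha)-b(x'+m\alpha)\big)+F_{l-1,m}\big(b(x+l\alpha)-b(x'+(m+1)\alpha)\big).
\]
The two differences are $\zeta\,b(y+(s+1)\alpha)$ and $\zeta\,b(y+s\alpha)$, with the same factor $\zeta=2\cos\frac\pi2(x+x'+(l+m+1)\alpha)$. The two terms therefore cancel.

It follows that $\langle J_x\varphi_E,F\varphi_{E'}\rangle=\langle\varphi_E,FJ_{x'}\varphi_{E'}\rangle$, and so
\[
|E-E'|\,|\langle\varphi_E,F\varphi_{E'}\rangle|\le4\kappa .
\]
If $|E-E'|\ge q^2\kappa$, then $|\langle\varphi_E,\varphi_{E'}\rangle|\le17q^{-2}$. Suppose one class contained $2q$ energies at mutual distances at least $q^2\kappa$. Their quasimodes would have a strictly diagonally dominant Gram matrix. They would then be linearly independent in a space of dimension $q+2N+1<2q$, which is impossible. Hence each of the $q^4$ classes is covered by $2q$ closed intervals of length $2q^2\kappa$.
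\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Given $d\in(0,1)$, choose $K\ge1$ with $(K/2-C_4)d\ge6$, and put $\varepsilon=d/24$. Let $C_3=C_3(\varepsilon,K)$ and $G_d=(2C_3)^{6/d}$. For large $n$, Corollary \ref{cover1} and Proposition \ref{cover2} give a cover of $\Sigma_\alpha$ by intervals $W$ such that
\[
\sum_W|W|^d\le4C_3^{\,n}q_n^{d/6-d/3}+2q_n^{5-6}=4C_3^{\,n}q_n^{-d/6}+\frac2{q_n}.
\]
If $G^*(\alpha)>G_d$, then $q_n\ge a_1\cdots a_n\ge G_d^{\,n}$ for infinitely many $n$. For these $n$ the sum is at most $4\cdot2^{-n}+2/q_n$, which tends to $0$. So $\Sigma_\alpha$ has zero $d$-dimensional Hausdorff measure. \qed

\subsection{Proof of Theorem \ref{thm1}}
If $G^*(\alpha)<\infty$, then $\dim_H\Sigma_\alpha>0$ by Theorem \ref{thm2}. If $G^*(\alpha)=\infty$, then Theorem \ref{thm3} applies for every $d\in(0,1)$, so $\dim_H\Sigma_\alpha=0$. The second equivalence follows from $a_1\cdots a_n\le q_n\le2^na_1\cdots a_n$. \qed

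\appendix
\section{A truncated Hilbert inequality}

A finite family of real numbers $\xi_r$ is \emph{$\delta$-separated} if $\tn{\xi_r-\xi_s}\ge\delta$ for $r\ne s$. Montgomery and Vaughan \cite[Theorem 1]{MV} proved that, for such a family and all complex numbers $w_r$,
\[
\Big|\sum_{r\ne s}\frac{w_r\overline{w_s}}{\sin\pi(\xi_r-\xi_s)}\Big|\le\frac1\delta\sum_r|w_r|^2 .
\]
Equivalently, the skew-symmetric matrix of this form has norm at most $1/\delta$. We need the following consequence.

\begin{lem}\label{hilbert}
Let $0<\delta\le1/2$, and let $(\xi_r)$ and $(\eta_s)$ be two $\delta$-separated families. Put $\mathcal C_{r,s}=1/\sin\pi(\xi_r-\eta_s)$ if $\tn{\xi_r-\eta_s}\ge\delta/2$, and $\mathcal C_{r,s}=0$ otherwise. Then $\|\mathcal C\|\le C/\delta$.
\end{lem}

\begin{proof}
Let $m=\lceil4/\delta\rceil$. Move each $\xi_r$ to a nearest point $\xi_r'$ of $m^{-1}\Z$, and each $\eta_s$ to a nearest point $\eta_s'$ of $m^{-1}(\Z+\frac12)$. No point moves by more than $\delta/8$. The new points are therefore distinct modulo $1$, and together they form a $1/(2m)$-separated family. By the Montgomery--Vaughan inequality, the matrix $\mathcal C'_{r,s}=1/\sin\pi(\xi_r'-\eta_s')$ has norm at most $2m$.

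If $\tn{\xi_r-\eta_s}\ge\delta/2$, then $|\mathcal C_{r,s}-\mathcal C'_{r,s}|\le C\delta/\tn{\xi_r-\eta_s}^2$. Each row and each column contains at most one remaining entry, and there $|\mathcal C'_{r,s}|\le m$. By the separation of the two families, all absolute row and column sums of $\mathcal C-\mathcal C'$ are at most $C/\delta$. The Schur test completes the proof.
\end{proof}

\end{document}
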